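# Topological simplicity of the special automorphism group of affine space in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an infinite field and $n\ge 2$. We prove that the group of polynomial automorphisms of $\mathbb A^n_k$ with Jacobian $1$ has no nontrivial proper closed normal subgroup. Shafarevich claimed this in characteristic zero, but his proof relied on a false Lie correspondence, and the statement was known only for $n=2$. We adapt the magnification argument of Blanc and Zimmermann by magnifying at a generic point at infinity. We also prove the analogous theorem for polynomial symplectomorphisms in characteristic zero.

## 1. Introduction

For a domain $A$, let $\operatorname{Aut}_n(A)$ be the group of polynomial automorphisms $f=(f_1,\dots,f_n)$ of $\mathbb A^n_A$, where $f_i\in A[x]=A[x_1,\dots,x_n]$. Let $\operatorname{SAut}_n(A)$ be the kernel of the Jacobian determinant $\operatorname{Jac}\colon \operatorname{Aut}_n(A)\to A^*$.

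An automorphism is *elementary* if it adds to one coordinate a polynomial in the others. The elementary automorphisms generate a subgroup $E_n(A)\subseteq\operatorname{SAut}_n(A)$. Over a field, this is the group of tame automorphisms with Jacobian $1$. We write $T_v$ for the translation $x\mapsto x+v$.

Throughout, $k$ is an infinite field. A subset of $\operatorname{Aut}_n(k)$ is *closed* if, for each $d$, it meets the set of automorphisms of degree at most $d$ in a Zariski closed subset. This is the usual ind-group topology.

### Previous results

Shafarevich claimed that $\operatorname{SAut}_n(k)$ is simple as an ind-group in characteristic zero ([Sh66] and [Sh81, Theorem 5]). He deduced this from the simplicity of its Lie algebra, using a correspondence between closed subgroups and Lie subalgebras that Furter and Kraft later disproved [FK]. The best results since then are the following.

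- Kraft [Kr] proved, for $k$ algebraically closed of characteristic zero, that every nontrivial homomorphism of ind-groups with source $\operatorname{SAut}_n(k)$ is a closed immersion. This does not settle the question, because a closed normal subgroup is not a priori the kernel of such a homomorphism.
- Over the same fields, Furter and Kraft [FK, Proposition 15.11.5] proved that a nontrivial closed normal subgroup of the larger group $\operatorname{Aut}_n(k)$ contains $E_n(k)$.
- Blanc [Bl, Theorem A], using work of Lewis [Le], proved for every infinite field and $n\ge2$ that a nontrivial closed normal subgroup of $\operatorname{SAut}_n(k)$ contains $E_n(k)$. By the Jung–van der Kulk theorem, this settles $n=2$.

Blanc describes the simplicity of $\operatorname{SAut}_n(k)$ as the main open question in this context. For $n\ge 3$ no explicit generating set of the group is known, and non-tame automorphisms exist for $n=3$ [SU].

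### New results

We settle the question in all dimensions and all characteristics.

**Theorem A.** *Let $k$ be an infinite field and $n\ge2$. Every nontrivial closed subgroup of $\operatorname{Aut}_n(k)$ normalised by $\operatorname{SAut}_n(k)$ contains $\operatorname{SAut}_n(k)$. In particular, $\operatorname{SAut}_n(k)$ has no nontrivial proper closed normal subgroup.*

The new ingredient is a degeneration theorem that applies to every automorphism and needs no knowledge of generators. For a family $g$ depending on $t$, we write $g|_{t=s}$ for its value at $s$.

**Theorem B.** *Let $k$ be an infinite field and $f\in\operatorname{SAut}_n(k)$. For every $a$ in some nonempty Zariski open subset of $k^n$, there is $h\in E_n(k[t,t^{-1}])$ such that*
$$g=h\circ f\circ T_{a/t}$$
*belongs to $\operatorname{SAut}_n(k[t])$ and satisfies $g|_{t=0}=\mathrm{id}$.*

**Corollary C.** *Let $k$ be an infinite field and $n\ge 2$.*

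1. *The closed normal subgroups of $\operatorname{Aut}_n(k)$ are $\{\mathrm{id}\}$, the whole group, and the groups $\operatorname{Jac}^{-1}(\mu)$ with $\mu\subset k^*$ a finite subgroup.*
2. *The subgroup generated by all $\mathbb G_a$-actions on $\mathbb A^n_k$ is dense in $\operatorname{SAut}_n(k)$. More precisely, every element of $\operatorname{SAut}_n(k)$ is the value at $t=0$ of a family in $\operatorname{SAut}_n(k[t])$ whose other values are each the product of a conjugate of a translation and a tame automorphism.*

**Theorem D.** *Let $k$ have characteristic zero and $m\ge1$. The group of polynomial symplectomorphisms of $\mathbb A^{2m}_k$ has no nontrivial proper closed normal subgroup.*

The case $m=1$ of Theorem D is Blanc's theorem.

The hypotheses of Theorem A cannot be dropped. Over a finite field the topology is discrete, and the action on $k^n$ has a nontrivial proper kernel. For $n=1$ in characteristic $p$, the group $\operatorname{SAut}_1(k)=(k,+)$ has the closed subgroup $\mathbb F_p$. Finally, $\operatorname{SAut}_2(\mathbb C)$ is not simple as an abstract group [Da].

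### The idea

Blanc and Zimmermann [BZ, §§3.1–3.2] prove that Cremona groups are topologically simple by magnifying a map at a fixed point. The family $g=t^{-1}f(tx)$ tends to a linear map. For $t\neq0$, the element $f\circ g^{-1}$ lies in every normal subgroup that contains the homotheties. Hence the normal closure of the linear group is dense.

This argument does not apply to $\operatorname{SAut}_n$, since a homothety has Jacobian $t^n$. We instead magnify at a point of the hyperplane at infinity, using
$$x\longmapsto [\,t:a+tx\,]=[\,1:x+a/t\,].$$
This magnification is a translation, so it has Jacobian $1$. The correction $h$ on the target can no longer be taken linear, and the task is to show that it can be taken tame.

We construct $h$ one coordinate at a time. When $a$ is generic, translating $x$ by $b$ has the same effect as replacing $a$ by $a+tb$, and this change is invisible at $t=0$. The limiting coordinate rings are therefore translation invariant. This forces them to be generated by additive polynomials, which a Euclidean algorithm can simplify.

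Section 2 contains three algebraic lemmas. Section 3 proves Theorem B, Section 4 proves Theorem A and Corollary C, and Section 5 proves Theorem D.

## 2. Three lemmas

**Lemma 1.** *Let $L$ be a field, and let $g\in L[t][x]^n$ be an automorphism over $L[t,t^{-1}]$. If the components of $\bar g=g|_{t=0}$ are algebraically independent over $L$, then $g\in\operatorname{Aut}_n(L[t])$.*

*Proof.* Fix $i$, and choose $e\ge0$ minimal such that $t^ex_i=P(g)$ for a polynomial $P$ with coefficients in $L[t]$. If $e>0$, setting $t=0$ gives $\bar P(\bar g)=0$. Then $t$ divides $P$, contradicting minimality. So $g^{-1}$ has coefficients in $L[t]$. ∎

A polynomial $\lambda\in L[x]$ is *additive* if $\lambda(x+y)=\lambda(x)+\lambda(y)$. In characteristic zero the additive polynomials are the linear forms. In characteristic $p$ they are the linear combinations of the monomials $x_i^{p^e}$.

Order monomials lexicographically, with $x_1>\dots>x_n$. An *echelon system* is a tuple $(\ell_1,\dots,\ell_r)$, $r\geq0$, of nonzero additive polynomials whose leading monomials are powers of distinct variables.

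Given an echelon system, put $C=L[\ell_1,\dots,\ell_r]$. Let $S$ be the set of monomials divisible by none of the leading monomials of the $\ell_i$. Every monomial is the leading monomial of exactly one product $\ell_1^{e_1}\cdots\ell_r^{e_r}m$ with $m\in S$. These products therefore form an $L$-basis of $L[x]$. In particular, the $\ell_i$ are algebraically independent, and
$$L[x]=\bigoplus_{m\in S}C\,m. \tag{1}$$

The next lemma is a form of Ore's Euclidean algorithm for additive polynomials [Or]. It does not require $L$ to be perfect.

**Lemma 2.** *Let $(\lambda_1,\dots,\lambda_j)$ be a tuple of additive polynomials in $L[x]$. By applying an element of $E_j(L)$ and a permutation, one can transform it into $(\ell_1,\dots,\ell_r,0,\dots,0)$, where $(\ell_1,\dots,\ell_r)$ is an echelon system.*

*Proof.* Suppose two nonzero entries $\lambda,\lambda'$ have leading monomials $x_i^q$ and $x_i^{q'}$, with $q\le q'$. The ratio $q'/q$ is $1$ or a power of the characteristic, so $\lambda^{q'/q}$ is additive. Subtracting a suitable multiple of it from $\lambda'$ either kills $\lambda'$ or lowers its leading monomial. Since monomials are well ordered, the process terminates. ∎

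**Lemma 3.** *Let $L$ be an extension of the infinite field $k$. Let $(\ell_1,\dots,\ell_r)$ be an echelon system in $L[x]$, and put $C=L[\ell_1,\dots,\ell_r]$. Suppose that $w\in L[x]$ satisfies*
$$w(x+b)-w(x)\in C\qquad\text{for all } b\in k^n .$$
*Then $w$ is the sum of an additive polynomial and an element of $C$.*

*Proof.* Let $J$ be the ideal of $L[x]$ generated by the $\ell_i$, and let $V$ be the $L$-span of $S$. By (1), $L[x]=J\oplus V$. Let $\pi\colon L[x]\to V$ be the projection, and identify $L[x,y]$ with $L[x]\otimes_L L[y]$. We use three facts.

- (a) If $v\in V$, then $v(x+y)\in V\otimes V$, because $S$ is closed under taking divisors.
- (b) If $u\in J$, then $(\pi\otimes\pi)(u(x+y))=0$, because the $\ell_i$ are additive.
- (c) If $c\in C$, then $\pi(c)=c(0)$, and $c(x+y)\equiv c(x)$ modulo the ideal $L[x]\otimes J$.

We may assume $w(0)=0$. Put
$$D(x,y)=w(x+y)-w(x)-w(y).$$
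The image of $D$ in the vector space $(L[x]/C)\otimes L[y]$ vanishes at every $y\in k^n$. Since $k$ is infinite, this image is zero. Thus $D\in C\otimes L[y]$, and by symmetry $D\in C\otimes C$. Also $D(x,0)=0$. By (c),
$$(\mathrm{id}\otimes\pi)(D)=0,\qquad\text{and hence}\qquad(\pi\otimes\pi)(D)=0. \tag{2}$$

Let $\lambda=\pi(w)$. By (a) and (b), the second equation in (2) reads $\lambda(x+y)-\lambda(x)-\lambda(y)=0$. So $\lambda$ is additive.

Put $u=w-\lambda\in J$. Then $D=u(x+y)-u(x)-u(y)$. Using (1), write $u=\sum_{m\in S}c_m m$ with $c_m\in C$. By (a) and (c), the first equation in (2) reads
$$\sum_{m\in S}c_m(x)\,m(x+y)=u(x).$$
Substituting $y=-x$ leaves only the term $m=1$. Hence $u=c_1\in C$. ∎

## 3. Magnification at a generic point at infinity

### 3.1. Setup

Fix $f\in\operatorname{Aut}_n(k)$. Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be indeterminates, and put
$$L=k(\alpha),\qquad \Lambda=L[t,t^{-1}],\qquad K=L(t),\qquad \mathcal O=L[t]_{(t)}=k[\alpha,t]_{(t)}.$$
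The ring $\mathcal O$ is a discrete valuation ring with fraction field $K$ and residue field $L$. A bar denotes the reduction map $\mathcal O[x]\to L[x]$. Put
$$F=(F_1,\dots,F_n)=f(x+\alpha/t)\in\operatorname{Aut}_n(\Lambda).$$

For $b\in k^n$, define a $k$-automorphism $\rho_b$ of $k[\alpha,t,x]$ by
$$\rho_b(\alpha)=\alpha-tb,\qquad \rho_b(t)=t,\qquad \rho_b(x)=x+b .$$
Its inverse is $\rho_{-b}$. It extends to $K[x]$ and preserves $\mathcal O$ and $\mathcal O[x]$. It fixes $x+\alpha/t$, and it induces the identity on $\mathcal O/t\mathcal O=L$. Therefore
$$\rho_b(F_i)=F_i,\qquad\text{and}\qquad \overline{\rho_b(u)}=\bar u(x+b)\quad\text{for all }u\in\mathcal O[x]. \tag{3}$$

Let $\mathcal T_j\subseteq\operatorname{Aut}_j(\Lambda)$ be the group generated by $E_j(\Lambda)$, the permutations of the coordinates, and the invertible diagonal matrices over $\Lambda$.

**Definition.** For $0\le j\le n$, a tuple $g=(g_1,\dots,g_j)$ of elements of $L[t][x]$ is *admissible* if

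1. $g=h(F_1,\dots,F_j)$ for some $h\in\mathcal T_j$, and
2. the ring $\mathcal O[g_1,\dots,g_j]$ is stable under $\rho_b$ for every $b\in k^n$.

If $g$ is admissible, then $(g_1,\dots,g_j,F_{j+1},\dots,F_n)$ is an automorphism over $K$. Hence the $g_i$ are algebraically independent over $K$, and
$$dg_1\wedge\dots\wedge dg_j\ne0,$$
where $d$ is the differential with respect to $x$. This form has coefficients in $L[t][x]$. Let $\delta(g)\ge0$ be the exponent of the largest power of $t$ dividing it.

Applying an element of $E_j(L)$ or a permutation to $g$ changes neither $\mathcal O[g_1,\dots,g_j]$ nor $\delta(g)$. These operations therefore preserve admissibility. They also commute with reduction modulo $t$.

### 3.2. The main step

The descent on $\delta$ below is similar to the one in Néron's smoothening process [BLR, Chapter 3].

**Proposition 4.** *For every $j\in\{0,\dots,n\}$, there is an admissible $j$-tuple $g$ such that $(\bar g_1,\dots,\bar g_j)$ is an echelon system.*

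*Proof.* We use induction on $j$. For $j=0$, take the empty tuple.

Let $j\ge1$. Call an admissible $j$-tuple *deficient* if $(\bar g_1,\dots,\bar g_{j-1})$ is an echelon system and $\bar g_j=0$.

Deficient tuples exist. Indeed, take the $(j-1)$-tuple given by induction and append $t^eF_j$, with $e>\deg f_j$. This element lies in $tL[t][x]$ and is fixed by every $\rho_b$.

Choose a deficient tuple $g$ with $\delta(g)$ minimal. Put
$$R=\mathcal O[g_1,\dots,g_j],\qquad C=L[\bar g_1,\dots,\bar g_{j-1}],\qquad w=g_j/t\in L[t][x].$$
The image of $R$ in $L[x]$ is $C$.

*Step 1: the action of $\rho_b$ on $w$.* The ring $R$ is a polynomial ring over $\mathcal O$. Thus $R/tR$ is a polynomial ring $L[y_1,\dots,y_j]$, where $y_i$ is the class of $g_i$. Since $\bar g_1,\dots,\bar g_{j-1}$ are algebraically independent and $\bar g_j=0$, the natural map
$$R/tR\longrightarrow \mathcal O[x]/t\mathcal O[x]=L[x]$$
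has kernel $(y_j)$.

Fix $b\in k^n$. The map $\rho_b$ induces compatible ring automorphisms of the source and the target, so it preserves this kernel. It therefore sends $y_j$ to $c\,y_j$ for some $c\in L^*$. This means that $\rho_b(g_j)=c\,g_j+tu$ for some $u\in R$. Dividing by $t$ gives
$$\rho_b(w)=c\,w+u,\qquad c\in L^*,\quad u\in R. \tag{4}$$

It follows that $R[w]=\mathcal O[g_1,\dots,g_{j-1},w]$ is stable under all $\rho_b$. Hence $g'=(g_1,\dots,g_{j-1},w)$ is admissible, and
$$\delta(g')=\delta(g)-1 .$$

*Step 2: $\bar w$ is additive modulo $C$.* Let $\Delta_b$ be the $L$-linear operator $v\mapsto v(x+b)-v(x)$ on $L[x]$. It preserves $C$, because $C$ is generated by additive polynomials. By (3) and (4),
$$\Delta_b\bar w\equiv(c-1)\bar w\pmod C .$$
The operator $\Delta_b$ lowers degrees, so $\Delta_b^M\bar w=0$ for large $M$. Hence $(c-1)^M\bar w\in C$, so either $c=1$ or $\bar w\in C$. In both cases $\Delta_b\bar w\in C$.

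This holds for every $b\in k^n$. Lemma 3 now gives
$$\bar w=\lambda+P(\bar g_1,\dots,\bar g_{j-1}),$$
with $\lambda$ additive and $P$ a polynomial over $L$.

*Step 3: conclusion.* In $g'$, replace $w$ by $w-P(g_1,\dots,g_{j-1})$. The reduction of the new tuple is $(\bar g_1,\dots,\bar g_{j-1},\lambda)$, whose entries are additive. Apply to the new tuple the operations that Lemma 2 provides for this reduction. We obtain an admissible tuple $g''$ with
$$\delta(g'')=\delta(g)-1,\qquad \overline{g''}=(\ell_1,\dots,\ell_r,0,\dots,0),$$
where $(\ell_1,\dots,\ell_r)$ is an echelon system.

Since $L[\ell_1,\dots,\ell_r]=C[\lambda]$, comparing transcendence degrees gives $r\ge j-1$. If $r=j-1$, then $g''$ is deficient, contradicting the minimality of $\delta(g)$. So $r=j$, and $g''$ is the required tuple. ∎

### 3.3. Proof of Theorem B

Assume $\operatorname{Jac}f=1$. Proposition 4 with $j=n$ gives $h\in\mathcal T_n$ such that $g=h\circ F$ has coefficients in $L[t]$ and $\bar g$ is an echelon system. By Lemma 1, $g\in\operatorname{Aut}_n(L[t])$, so $\bar g\in\operatorname{Aut}_n(L)$.

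In the decomposition (1) for $\bar g$ we thus have $C=L[x]$, which forces $S=\{1\}$. So the leading monomials of the $\bar g_i$ are $x_1,\dots,x_n$ in some order. After a permutation,
$$\bar g_i\in L^*x_i+L[x_{i+1},\dots,x_n].$$
Hence $\bar g$ is triangular up to a permutation, and it belongs to $\mathcal T_n$. Replacing $h$ by $\bar g^{-1}\circ h$, we may assume that $\bar g=\mathrm{id}$.

Now $\operatorname{Jac}g$ lies in $L[t]^*=L^*$ and equals $1$ at $t=0$. Therefore $\operatorname{Jac}g=1$ and $\operatorname{Jac}h=1$.

Permutations and diagonal matrices normalise $E_n(\Lambda)$. So $h$ is the product of an element of $E_n(\Lambda)$ and a matrix, which must have determinant $1$. Since $\Lambda$ is a Euclidean ring, $\operatorname{SL}_n(\Lambda)$ is generated by elementary matrices. Thus $h\in E_n(\Lambda)$.

It remains to specialise $\alpha$. Write $h$ as a finite product of elementary automorphisms. There is a nonzero $Q\in k[\alpha]$ such that all the factors have coefficients in $k[\alpha,Q^{-1}][t,t^{-1}]$. Then $g=h\circ F$ has coefficients in $k[\alpha,Q^{-1}][t]$ and is congruent to the identity modulo $t$.

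For any $a\in k^n$ with $Q(a)\ne0$, substitute $\alpha=a$. This gives $h^a\in E_n(k[t,t^{-1}])$ such that $h^a\circ f\circ T_{a/t}$ has coefficients in $k[t]$ and equals the identity at $t=0$. By Lemma 1 it belongs to $\operatorname{SAut}_n(k[t])$. ∎

**Example.** Consider the Nagata automorphism
$$f=(x-2y\omega-z\omega^2,\ y+z\omega,\ z),\qquad \omega=xz+y^2.$$
Put $(X,Y,Z)=f(x,y,z+1/t)$. Then
$$Z=z+1/t,\qquad Y=y+Z^2x+Zy^2,\qquad X+Y^2/Z-Y/Z^2=-y/Z^2 .$$
The polynomial $\sigma=t\sum_{i=0}^{5}(1-tZ)^i$ agrees with $1/Z$ modulo $t^7$ in $k[z][[t]]$. It follows that
$$\bigl(t^2Y,\ -t^{-2}(X+\sigma Y^2-\sigma^2Y),\ Z-1/t\bigr)\equiv(x,y,z)\pmod t .$$
As a function of $(X,Y,Z)$, the left side is a tame automorphism $h$ with Jacobian $1$.

## 4. Closed normal subgroups

Call a subset $N\subseteq\operatorname{Aut}_n(k)$ *limit-closed* if it has the following property:

> If $g\in\operatorname{Aut}_n(k[t])$ and $g|_{t=s}\in N$ for all $s\in k^*$, then $g|_{t=0}\in N$.

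Closed subsets are limit-closed, because $s\mapsto g|_{t=s}$ is continuous and $k^*$ is Zariski dense in $k$.

We use no other property of the topology. So Theorems A and D also hold for any coarser topology. Over a local field, they also hold for the inductive limit of the Euclidean topologies.

The next proposition is due to Blanc [Bl], and the conclusion of its second step is due to Lewis [Le]. We include a short proof to keep the paper self-contained.

**Proposition 5.** *Let $n\ge2$, and let $N\ne\{\mathrm{id}\}$ be a limit-closed subgroup of $\operatorname{Aut}_n(k)$ normalised by $\operatorname{SAut}_n(k)$. Then $N\supseteq E_n(k)$.*

*Proof. Step 1: $N$ contains a nontrivial translation.* This step uses only conjugation by translations.

Take $f\in N\setminus\{\mathrm{id}\}$. If $f$ commutes with all translations, then $f(v)=f(0)+v$ for all $v\in k^n$, so $f$ is itself a translation. Otherwise, choose $v$ such that $f$ does not commute with $T_v$, and put
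$$\gamma=T_{-\varepsilon v}\circ f^{-1}\circ T_{\varepsilon v}\circ f\in\operatorname{SAut}_n(k[\varepsilon]).$$
All values of $\gamma$ lie in $N$. Its value at $0$ is the identity, and its value at $1$ is not. Write
$$\gamma=x+\sum_{i\ge1,\ j\ge0}\varepsilon^i u_{ij}(x),$$
where $u_{ij}\in k[x]^n$ is homogeneous of degree $j$. If only terms with $j=0$ occur, then $\gamma|_{\varepsilon=1}$ is a nontrivial translation.

Otherwise, choose positive integers $c,d$ with $c/d=\max\{j/i: u_{ij}\ne0\}$. For $\beta\in k^n$, we have
$$T_{-\beta/t^d}\circ\gamma|_{\varepsilon=t^c}\circ T_{\beta/t^d}=x+\sum_{i,j}t^{ci-dj}\,u_{ij}(\beta+t^dx).$$
This family has coefficients in $k[t]$, and its values at $t\in k^*$ lie in $N$. Its value at $0$ is the translation by $\sum_{ci=dj}u_{ij}(\beta)$. By Lemma 1 and limit-closedness, this translation lies in $N$. The $u_{ij}$ with $ci=dj$ have distinct degrees and are not all zero, so the translation is nontrivial for a suitable $\beta$.

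*Step 2: $N$ contains every elementary automorphism.* Since $\operatorname{SL}_n(k)$ acts transitively on $k^n\setminus\{0\}$, the group $N$ contains all translations.

Put $x'=(x_2,\dots,x_n)$, and write $e_q=(x_1+q(x'),x')$ for $q\in k[x']$. For $b=(0,b')\in k^n$,
$$e_q^{-1}\circ T_{-b}\circ e_q\circ T_b=e_{q(x'+b')-q(x')}\in N .$$
Let $W$ be the additive group generated by all the differences $q(x'+b')-q(x')$. It is a $k$-subspace of $k[x']$, and $e_q\in N$ for every $q\in W$. We show that $W=k[x']$.

Let $r\ge0$, and let $m$ be a monomial in $x_3,\dots,x_n$. Choose $M>r$ with $\binom Mr\ne0$ in $k$. In characteristic zero take $M=r+1$. In characteristic $p$ take $M=p^e-1$ with $e$ large, so that $\binom Mr=(-1)^r$ in $k$. For every $s\in k$,
$$\bigl((x_2+s)^M-x_2^M\bigr)m=\sum_{i<M}\binom Mi s^{M-i}x_2^i\,m\ \in W .$$
Since $k$ is infinite, every coefficient of this polynomial in $s$ lies in $W$. Hence $x_2^r m\in W$, and $W=k[x']$.

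The same argument applies to each coordinate in place of $x_1$. ∎

**Proof of Theorem A.** Let $N$ be a subgroup as in the statement, and let $f\in\operatorname{SAut}_n(k)$. Take $a$, $h$ and $g$ as in Theorem B. Following the final step of [BZ], consider the family
$$f\circ g^{-1}=\bigl(f\circ T_{-a/t}\circ f^{-1}\bigr)\circ h^{-1}\ \in\operatorname{SAut}_n(k[t]). \tag{5}$$
At $t=s\in k^*$, the first factor is an $\operatorname{SAut}_n(k)$-conjugate of a translation, and the second lies in $E_n(k)$. By Proposition 5, both belong to $N$. The value of (5) at $t=0$ is $f$. Since $N$ is limit-closed, $f\in N$. ∎

**Proof of Corollary C.** By Theorem A, a nontrivial closed normal subgroup $N$ of $\operatorname{Aut}_n(k)$ equals $\operatorname{Jac}^{-1}(\mu)$, where
$$\mu=\{c\in k^*:(cx_1,x_2,\dots,x_n)\in N\}.$$
This subgroup is Zariski closed in $k^*$, so it is finite or equal to $k^*$. Conversely, all the listed groups are closed and normal. This proves the first part.

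The second part follows from (5), since every elementary automorphism and every conjugate of a translation belongs to a $\mathbb G_a$-action. ∎

## 5. Polynomial symplectomorphisms

Let $\operatorname{char}k=0$ and $n=2m$. Equip $k[x]$ with the standard Poisson bracket. Thus $\{x_i,x_{m+j}\}=\delta_{ij}$ and $\{x_i,x_j\}=\{x_{m+i},x_{m+j}\}=0$ for $1\le i,j\le m$. A polynomial automorphism is a *symplectomorphism* if its components satisfy the same relations.

Write points as $(q,p)$, with $m$ coordinates in each block. For a domain $A\supseteq k$, let $H(A)$ be the group generated by $\operatorname{Sp}_{2m}(A)$ and the *shears*
$$(q,p)\mapsto(q,\ p+\nabla U(q)),\qquad U\in A[q].$$

**Proof of Theorem D.** Let $N$ be a nontrivial limit-closed normal subgroup of the group of symplectomorphisms.

*Step 1: $N\supseteq H(k)$.* By Step 1 of Proposition 5, $N$ contains a nontrivial translation. Since $\operatorname{Sp}_{2m}(k)$ is transitive on nonzero vectors, $N$ contains all translations.

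Commutators of shears with translations give the shears with potentials $U(q+b)-U(q)$. As in Step 2 of Proposition 5, these differences generate $k[q]$ additively. So $N$ contains all shears. In particular it contains the linear shears with $U=cq_1^2$, $c\in k$. Their linear symplectic conjugates are the symplectic transvections, which generate $\operatorname{Sp}_{2m}(k)$.

*Step 2: normalising the first $m$ coordinates.* Let $f$ be a symplectomorphism, and use the notation of §3.1.

Every element of $\mathcal T_m$ is the first block of an element of $H(\Lambda)$. It suffices to check this on generators. A matrix $M$ lifts to $(Mq,(M^{\mathsf T})^{-1}p)$. The elementary map $q_1\mapsto q_1+u(q_2,\dots,q_m)$ lifts to $\iota^{-1}\circ\theta\circ\iota$, where $\theta$ is the shear with $U=-q_1u$, and $\iota$ sends $(q_1,p_1)$ to $(p_1,-q_1)$ and fixes the other coordinates.

Apply Proposition 4 with $j=m$. We obtain $h\in H(\Lambda)$ such that
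$$h\circ F=(Q_1,\dots,Q_m,P_1,\dots,P_m),$$
where $Q_i\in L[t][x]$ and the $\bar Q_i$ are independent linear forms. These forms Poisson commute, so they extend to a linear symplectic coordinate system $(\bar Q,r)$ over $L$. Their Poisson centraliser in $L[x]$ is therefore $L[\bar Q]$.

*Step 3: removing the poles of the $P_i$.* Suppose $P_i$ has a pole of order $e>0$ at $t=0$. Since $\{Q_j,t^eP_i\}=t^e\delta_{ij}$, the reduction of $t^eP_i$ commutes with every $\bar Q_j$. So it equals $\phi(\bar Q)$ for some polynomial $\phi$ over $L$. Then $P_i-t^{-e}\phi(Q)$ has a pole of smaller order and the same brackets with the $Q_j$. Repeating this gives
$$P_i=P_i'+\phi_i(Q),\qquad P_i'\in L[t][x],\quad \phi_i\in t^{-1}L[t^{-1}][q].$$

The bracket relations give
$$\{P_i',P_j'\}=(\partial_i\phi_j-\partial_j\phi_i)(Q).$$
The left side has no pole. The polynomial $\partial_i\phi_j-\partial_j\phi_i$ involves only negative powers of $t$, and the $\bar Q_i$ are algebraically independent. So the right side has a pole unless this polynomial is zero.

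Hence $(\phi_1,\dots,\phi_m)$ is a gradient. After composing $h$ with a shear, we may assume that $g=h\circ F=(Q,P')$ has coefficients in $L[t]$.

*Step 4: conclusion.* Each $\overline{P_i'}-r_i$ commutes with all the $\bar Q_j$, so it equals $\psi_i(\bar Q)$ for some polynomial $\psi_i$ over $L$. The relations $\{\overline{P_i'},\overline{P_j'}\}=0$ show that $(\psi_1,\dots,\psi_m)$ is a gradient. Thus $\bar g\in H(L)$. Replacing $h$ by $\bar g^{-1}\circ h$, we may assume that $\bar g=\mathrm{id}$.

Specialise $\alpha$ as in §3.3. This gives $a\in k^n$ and $h\in H(k[t,t^{-1}])$ such that $g=h\circ f\circ T_{a/t}$ lies in $\operatorname{Aut}_n(k[t])$ and is the identity at $t=0$. By Step 1, the family (5) takes values in $N$ for $t\in k^*$. Its value at $0$ is $f$, so $f\in N$. ∎

## References

[Bl] J. Blanc, *Topological simplicity of the group of automorphisms of the affine plane*, arXiv:2411.17143.

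[BZ] J. Blanc and S. Zimmermann, *Topological simplicity of the Cremona groups*, Amer. J. Math. 140 (2018); arXiv:1511.08907.

[BLR] S. Bosch, W. Lütkebohmert and M. Raynaud, *Néron Models*, Springer, 1990.

[Da] V. I. Danilov, *Non-simplicity of the group of unimodular automorphisms of an affine plane*, Mat. Zametki 15 (1974), 289–293.

[FK] J.-P. Furter and H. Kraft, *On the geometry of the automorphism groups of affine varieties*, arXiv:1809.04175.

[Kr] H. Kraft, *Automorphism groups of affine varieties and a characterization of affine $n$-space*, Trans. Moscow Math. Soc. 78 (2017), 171–186.

[Le] D. Lewis, *Normal subgroups generated by a single polynomial automorphism*, arXiv:1709.04510.

[Or] O. Ore, *On a special class of polynomials*, Trans. Amer. Math. Soc. 35 (1933), 559–584.

[Sh66] I. R. Shafarevich, *On some infinite-dimensional groups*, Rend. Mat. e Appl. (5) 25 (1966), 208–212.

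[Sh81] I. R. Shafarevich, *On some infinite-dimensional groups. II*, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 214–226.

[SU] I. P. Shestakov and U. U. Umirbaev, *The tame and the wild automorphisms of polynomial rings in three variables*, J. Amer. Math. Soc. 17 (2004), 197–227.
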